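\documentclass[twoside,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{Definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\xd}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ls}{\lesssim}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Vakonomic constraints on Lie algebras and a nilpotent group\\ with no contractible small ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The minimal action of a kinetic Lagrangian under a linear vakonomic constraint is studied near the initial configuration. Its sublevel sets are sub-Riemannian balls. A constraint in a nilpotent Lie algebra is constructed for which no small ball of the corresponding Lie group is contractible, whatever its center and radius, and no small sphere is a homotopy sphere. Their total Betti numbers exceed any prescribed power of the inverse radius. Thus Montgomery's problem on the topology of small balls has a negative answer even for homogeneous spaces, with failure at every point and at every small scale. For constraints of corank one the answer is shown to be positive in every step.
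\end{abstract}

\section{Introduction}

Variational problems with constraints on velocities go back to Lagrange. Following A.~Weinstein \cite{We} and E.~Mart\'{\i}nez \cite{Ma}, one can pose them on Lie algebroids, which puts tangent bundles and Lie algebras on the same footing. K.~Grabowska and J.~Grabowski \cite{GG} developed this calculus for general algebroids and derived the equations for normal solutions of the vakonomic problem. They pointed out that these equations do not describe the whole problem, because of abnormal paths, and they left aside the questions which such paths raise.

The simplest object which does describe the whole problem is the minimal action, viewed as a function of the final configuration. For a kinetic Lagrangian without constraints, the Euler-Lagrange flow identifies its small sublevel sets with Euclidean balls. Under a linear bracket-generating constraint the sublevel sets are sub-Riemannian balls, and no such identification is available. Whether small balls are still homeomorphic to Euclidean ones is among the open problems in R.~Montgomery's book \cite[Section 10.3]{Mo2}. A.~Agrachev \cite{Ag} noted that even their contractibility was unknown. In Carnot groups the answer is positive, thanks to dilations. Yu.~Baryshnikov \cite{Ba} gave a positive answer in step two. The strongest result we know is due to L.~Rizzi and G.~Rovelli \cite{RR}, who assume only that the Morse index of each abnormal minimizer of the nilpotent approximation exceeds its corank. They ask again whether small balls are contractible in general. The related problems of smoothness of minimizers and of the Sard property have recently been answered in the negative \cite{CJ,LRT,WZ}.

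In this paper we take up the question in the setting most favorable to a positive answer, that of a constraint in a Lie algebra. The resulting structure on the Lie group is analytic and equiregular, and it has no exceptional points. We prove the following (Theorem \ref{main}).

\medskip\noindent
{\it For every $N$ there is a simply connected nilpotent Lie group with a left-invariant sub-Riemannian metric in which all open balls, closed balls and spheres of sufficiently small radius $r$ have total mod $2$ Betti number at least $r^{-N}$.}

\medskip\noindent
Hence a positive answer cannot be recovered by assuming analyticity or equiregularity, by choosing a generic center, or by passing to a sequence of good radii. In the opposite direction, we show that small balls are standard for all constraints of corank one, in particular for all distributions in dimension three (Theorem \ref{cor1}).

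The homogeneous case has its own difficulties. A property of a single curve can often be transferred to a group by lifting the system to a free Carnot group. This is useless here, since all balls of the lift are standard. Moreover, there are no arbitrary functions at our disposal, so finitely many structure constants have to produce new topology at infinitely many scales.

Our group carries a finite $2$-group of symmetries. By Smith theory it is enough to show that the symmetric points of a ball fall into many pieces. We arrange that a path which reaches a symmetric point with almost the least possible action is forced to carry out a computation. Certain variables must stay almost constant, and others must wind around circles. A relation between the two then forces two coordinates of the end-point to be very close to fractions with bounded denominators. The pieces are labeled by these fractions.

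Several ingredients are classical. Confining a path by the vanishing of an integral $\int P\,\xd x$ with $P\ge0$ is the mechanism behind rigid curves and abnormal minimizers \cite{BH,Mo1,CJ}. We also use Hurwitz's proof of the isoperimetric inequality, the distortion of the center of a nilpotent lattice, and a regularity theorem of H.~Sussmann \cite{Su}. The proof in corank one uses a convexity idea of B.~Polyak \cite{Po}. The dimension and the step of our group are enormous, and the method does not tell in which degrees the cohomology lies.

Section 2 fixes the notation, treats corank one, and explains how polynomial systems give rise to constraints in Lie algebras. Section 3 studies the building blocks of the example, which is defined in Section 4. In Section 5 we describe its symmetric end-points of almost minimal action. The main theorem is deduced in Section 6.

\section{Linear constraints and the minimal action}

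Consider a vector subbundle $S$ of a Lie algebroid, with a Euclidean metric and the Lagrangian $L(v)=|v|^2$. We need two cases. In the first, $S$ is a bracket-generating distribution on a manifold. In the second, $S$ is a generating subspace of a Lie algebra $\mathfrak g$, and we identify it with a left-invariant distribution on the simply connected group $G$. In an orthonormal frame $(X_i)$ of $S$, an admissible path is given by a control $u\in L^2[0,1]$ through
$$\dot q(\tau)=\sum_iu_i(\tau)X_i(q(\tau)),\qquad q(0)=q_0 .$$
Its action is $\|u\|^2$. Throughout, $\|\cdot\|$ is the $L^2$-norm and $\tau\in[0,1]$ is the time. In a group, $q_0$ is the identity.

The {\it minimal action} $W(q)$ is the infimum of $\|u\|^2$ over the paths ending at $q$. It is the squared sub-Riemannian distance from $q_0$. Put
$$B_r=\{W<r^2\},\qquad \bar B_r=\{W\le r^2\},\qquad \Sigma_r=\{W=r^2\}.$$
The end-point map is smooth and $W$ is continuous. For small $r$ the set $\bar B_r$ is compact, and the infimum is attained at its points (see \cite{ABB}).

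\begin{theo}\label{cor1}
For a bracket-generating distribution of corank one and all small $r$, the pair $(\bar B_r,\Sigma_r)$ is homeomorphic to a closed Euclidean ball with its boundary.
\end{theo}

\begin{proof}
Choose coordinates $(x,z)$ centered at $q_0$, with $z\in\R$, such that $\xd x$ is an isomorphism on $S_{q_0}$. The map $u\mapsto x(q(1))$ is a submersion at $u=0$, so it is the first component of a chart $u\mapsto(x,v)$ of $L^2$. In this chart the action has a coercive Hessian at the origin, hence it is strictly convex nearby. For small $r$ the set $C=\{\|u\|\le r\}$ is therefore strictly convex in the chart, with dense interior $C^\circ=\{\|u\|<r\}$.

The $x$-projection $\Delta$ of $C$ is also that of $\bar B_r$, so it is a compact convex body, and $C^\circ$ projects onto its interior. The fibers of $C$ are convex. Over $\partial\Delta$ they are single points, and over the interior the fibers of $C^\circ$ are dense in them. Apply the end-point map and recall that $\bar B_r$ is compact and $B_r$ is open. We get
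$$\bar B_r=\{x\in\Delta,\ z_-(x)\le z\le z_+(x)\},\qquad B_r=\{x\in\Delta,\ z_-(x)<z<z_+(x)\},$$
with $z_-=z_+$ exactly on $\partial\Delta$. By compactness, $z_+$ and $-z_-$ are upper semicontinuous, hence continuous at the points of $\partial\Delta$. By openness, they are lower semicontinuous in the interior. So $z_\pm$ are continuous, and a fiberwise affine map gives the homeomorphism.
\end{proof}

For a subset $Z$ of a Euclidean space let $\mathsf b(Z)=\sum_i\dim\check H^i(Z;\Z/2)\le\infty$ be its total Betti number in \v Cech cohomology. It equals $1$ for contractible sets and $2$ for homotopy spheres. If a finite $2$-group $K$ acts on $Z$, then the fixed set satisfies the {\it Smith inequality}
\begin{equation}\label{smith}
\mathsf b(Z^K)\le \mathsf b(Z).
\end{equation}
For $K=\Z/2$ this holds for all paracompact spaces of finite covering dimension \cite[Chapter III, Theorem 7.9]{Br}. The general case follows by induction on the order of $K$. In particular, $\mathsf b(Z)\ge j$ if $Z^K$ contains $j$ disjoint nonempty subsets which are open and closed in it.

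Call a family of polynomial vector fields $X_i$ on a Euclidean space $\mathcal X$ {\it triangular} if the coordinates can be ordered so that every component of every $X_i$ depends only on the preceding coordinates. Give the coordinates rapidly increasing positive weights. Then all $X_i$ lower the weighted degree of polynomials, so they generate a finite-dimensional nilpotent Lie algebra $\mathfrak g$. If the $X_i$ are linearly independent over $\R$, we declare them an orthonormal basis of a constraint $S\subset\mathfrak g$.

The group $G=\exp\mathfrak g$ acts on $\mathcal X$ on the right, and the end-point $g\in G$ of a control acts as the time-one flow of that control. The action is faithful, because a locally nilpotent derivation is the logarithm of its exponential. Let $K$ be a finite group of linear maps of $\mathcal X$ which permute the $X_i$ up to sign. It acts on $G$ by automorphisms preserving $W$, and $\kappa(q\cdot g)=\kappa(q)\cdot\kappa(g)$ for $\kappa\in K$. Consequently:
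\begin{itemize}
\item[(F1)] if $g\in G^K$, then the point $0\cdot g\in\mathcal X$ is fixed by $K$;
\item[(F2)] if the time-one flow of a control commutes with $K$ on all of $\mathcal X$, then its end-point lies in $G^K$.
\end{itemize}
The subgroup $G^K=\exp\mathfrak g^K$ is connected.

\section{Auxiliary constrained systems}

We write $f\ls f'$, or $f=O(f')$, if $|f|\le Cf'$. The constant may depend on fixed data, such as the integers and the uniform bounds in a statement, but not on paths or small parameters.

\head{1. Selectors.}
Let $a\ge4$. On the group of upper unitriangular matrices $(p_{ij})_{0\le i,j\le a}$ consider the left-invariant system $\dot p_{ij}=p_{i,j-1}u_j$, $i<j$. A {\it selector} is the system obtained by dropping the central coordinate $p_{0a}$. We keep its differential
$$\xd z=p_{0,a-1}u_a\,\xd\tau .$$
A control is a {\it loop} if it leads the selector from the identity back to the identity. Its end-point in the matrix group is then central. Hence the selector returns to any initial point, and $\int\xd z$ does not depend on that point.

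For a loop starting at the identity and $1\le j<a$, induction shows that $|p_{0j}(\tau)|$ is bounded both by $(\int_0^\tau|u|)^j$ and by $(\int_\tau^1|u|)^j$. Therefore
\begin{equation}\label{sel}
\|\dot z\|\le\|u\|^a,\qquad \int_{[0,\ve]\cup[1-\ve,1]}|\xd z|\le2\ve^{a/2}\|u\|^a .
\end{equation}
By scaling and time reversal, the least action of a loop with $\int\xd z=t$ is $c_0|t|^{2/a}$, where $c_0\ge1$.

Take several loops, with actions $E_\alpha$, whose integrals $\int\xd z$ add up to $t>0$. Let $E_1$ be the largest action and $E'$ the sum of the others. Then $c_0^{a/2}t\le\sum E_\alpha^{a/2}\le E_1^{a/2-1}(E_1+E')$. The inequality of weighted means gives $c_0t^{2/a}\le E_1+\frac2aE'$, so that
\begin{equation}\label{conc}
\sum_\alpha E_\alpha\ \ge\ c_0t^{2/a}+\tfrac12E'.
\end{equation}
Thus an efficient motion uses essentially one selector.

The group $K_0\simeq(\Z/2)^{a-1}$ of matrices $\operatorname{diag}(1,\pm1,\dots,\pm1,1)$ acts on a selector by conjugation. It changes signs of controls, preserves $\xd z$, and fixes only the identity.

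Fix a loop $u^*$ of least action with $\int\xd z=1$. By \cite{Su}, a constant-speed minimizer of a real-analytic sub-Riemannian structure is real-analytic on an open dense set of times. A cyclic shift of time conjugates the end-point, which is central, so it produces another such loop. We may therefore assume that $u^*$ is analytic at $0$ and at $1$. Let $\Gamma(\tau)$ be its matrix trajectory. The continuous function $\Gamma_{01}$ is not constant, so its powers are linearly independent. Hence for every $d\ge1$ there is a bounded function $v_d$ with
\begin{equation}\label{gate}
\int_0^1(c+\Gamma_{01})^d\,v_d\,\xd\tau=1\quad\text{for all }c\in\R .
\end{equation}
Let $\mathcal V$ be the span of $1$, $\cos2\pi\tau$, $\sin2\pi\tau$ and the entries of $\Gamma$. For any multiple of $u^*$ and any initial point, the function $z(\tau)$ belongs to $\mathcal V$.

\begin{lem}\label{load}
For $d\ge1$ and small $h>0$ there is a function $v=O(1/h)$ on $[0,h]$ such that
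$$\int_0^h\big(c+\sin(\pi\tau/h)\big)^df\,v\,\xd\tau=f(0)\quad\text{for all }c\in\R,\ f\in\mathcal V .$$
In particular $\int v=0$. The same holds on $[1-h,1]$, with $\sin(\pi(1-\tau)/h)$ and $f(1)$.
\end{lem}

\begin{proof}
The germs at $0$ of elements of $\mathcal V$ have a basis $f_0=1$, $f_i=\tau^{n_i}+\dots$, with $0=n_0<n_1<\cdots$. Put $v(h\tau)=w(\tau)/h$. The required conditions are
$$\int_0^1\sin^j(\pi\tau)\,h^{-n_i}f_i(h\tau)\,w(\tau)\,\xd\tau=\delta_{i0}\delta_{jd},\qquad 0\le j\le d .$$
As $h\to0$, the functions multiplying $w$ converge uniformly to the linearly independent functions $\tau^{n_i}\sin^j\pi\tau$. Their Gram matrices have bounded inverses, so there is a uniformly bounded solution in their span. The other end is treated in the same way.
\end{proof}

\head{2. An isoperimetric test for constancy.}
For a path $J$ in $\C$ put $\area J=\frac12\int\im(\bar J\,\xd J)$. If $J$ is closed and $\dot J=\sum_{j\ne0}c_je^{2\pi ij\tau}$, then $4\pi\area J=\sum|c_j|^2/j$. Hence
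\begin{equation}\label{iso}
\|\dot J\|^2-4\pi\area J\ \ge\ \tfrac12\dist\big(\dot J,\ \C e^{2\pi i\tau}\big)^2 .
\end{equation}
A {\it standard circle} is a path $Y$ with $Y(0)=0$ and $\dot Y=ce^{2\pi i\tau}$, $|c|^2=4\pi$. It has area $1$, and $\frac12\im(\bar Y\dot Y)=1-\cos2\pi\tau$. We write $\langle f\rangle=\int_0^1f\,\xd\tau$.

\begin{lem}\label{test}
Let $f$ be a real function with $f=O(1)$. Let $x$ be a real path and $y$ a complex path with $\|\dot x-1\|+\|\dot y-\dot Y\|\ls\epsilon\le1$, for a standard circle $Y$. Put $J(\tau)=\int_0^\tau f\,\xd y$. If
$$J(1)=O(\epsilon),\qquad \int f^2\xd x-\area J=O(\epsilon),$$
then $\|f-\langle f\rangle\|^2\ls\epsilon$.
\end{lem}

\begin{proof}
Let $J_0$ be the closed path from $0$ with $\dot J_0=f\dot Y-\langle f\dot Y\rangle$. Its derivative is within $O(\epsilon)$ of both $\dot J$ and $f\dot Y$ in $L^2$. So $\|\dot J_0\|^2=4\pi\int f^2\xd x+O(\epsilon)$ and $\area J_0=\area J+O(\epsilon)$. By (\ref{iso}), the squared distance from $f\dot Y$ to $\C\dot Y$ is $O(\epsilon)$.
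\end{proof}

\head{3. Counters.}
Fix integers $m,M\ge2$ and put $D=2Mm$. For $\rho\in\R$ and $\xi\in\C^m$ let
$$P(\xi,\rho)=\sum_i\big(\rho^2-|\xi_i-\rho|^2\big)^2+\sum_{i<j}|\xi_i|^2|\xi_j|^2 .$$
For $\rho>0$ its zero set is a bouquet of $m$ circles through the origin. Define a $1$-form in $\zeta\in\C$, with parameter $\rho$, by
\begin{equation}\label{form}
\vt(\zeta,\rho)=\frac1{2\pi}\im\left(\frac{\rho^M\zeta^M-(\rho^2-|\zeta-\rho|^2)^M}{\zeta-\rho}\,\xd\zeta\right).
\end{equation}
The fraction is a polynomial in $\zeta,\bar\zeta,\rho$, homogeneous of degree $2M-1$, which vanishes to order $M$ at $\zeta=0$. The first term of the numerator contributes a form $\vt^0$ which is closed on $\C\setminus\{\rho\}$ and has period $\rho^{2M}$. The second term vanishes to order $M$ on the circle $|\zeta-\rho|=|\rho|$.

A {\it counter} is a unitriangular matrix $(T_{ij})_{0\le i,j\le m}$ driven by
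\begin{equation}\label{cnt}
\xd T_{ij}=T_{i,j-1}\,\vt(\xi_j,\rho),\qquad i<j .
\end{equation}
If it starts at the identity, then $T_{0m}(1)$ is an $m$-fold iterated integral. Suppose that $\xi$ has length at most $\Lambda\ge1$ and the forms are bounded along it. Then the variation of $T_{0m}$ is $O(\Lambda^m)$, and changing the forms by $O(\epsilon)$ changes $T_{0m}(1)$ by $O(\epsilon\Lambda^m)$. Below, $E_{ij}$ are the matrix units.

\begin{lem}\label{count}
{\rm(a)} For every integer $N\ge1$ there is a word of length $O(N^{1/m})$ in $m$ letters and their inverses whose value at the matrices $1+c_iE_{i-1,i}$ is $1+Nc_1\cdots c_mE_{0m}$, for all real $c_i$.

{\rm(b)} Let $\rho$ be a constant in a fixed compact subset of $(0,\infty)$, and let $\epsilon$ be small. Let $\xi$ be a path of length at most $\Lambda\ge1$ with $\xi(0)=0$, $|\xi(1)|\le\epsilon$ and $P(\xi,\rho)\le\epsilon^4$. Then the counter starting at the identity satisfies
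$$T_{0m}(1)=N\rho^D+O(\epsilon^M\Lambda^m)\quad\text{for some }N\in\Z .$$
\end{lem}

\begin{proof}
(a) The iterated commutator of the powers $j_1,\dots,j_m$ of the consecutive letters has length $O(\max j_i)$ and realizes $N=j_1\cdots j_m$. Expansion in the base $\lfloor N^{1/m}\rfloor+1$ writes any $N$ as a sum of at most $m$ such products, with factors not exceeding the base.

(b) Near zero, $\vt^0=\xd F$ with $F=O(|\zeta|^{M+1})$. Let $\psi$ be a cut-off function equal to $1$ for $|\zeta|\le2$ and to $0$ for $|\zeta|\ge3$. The form $\vt'=\vt^0-\xd(\psi(\zeta/\epsilon)F)$ is closed, has period $\rho^{2M}$, and vanishes for $|\zeta|\le2\epsilon$. Along each $\xi_i$ it differs from $\vt$ by $O(\epsilon^M)$, so we may replace $\vt$ by $\vt'$.

The open sets $\{\tau:|\xi_i|>\epsilon\}$ are disjoint, since $|\xi_i||\xi_j|\le\epsilon^2$. On only finitely many of their components does $|\xi_i|$ exceed $2\epsilon$. On such a component only the $i$th form is nonzero. Its integral lies in $\rho^{2M}\Z$, because the arc can be closed inside the disc of radius $\epsilon$. So $T(1)$ is a product of matrices $1+j\rho^{2M}E_{i-1,i}$ with $j\in\Z$, and its corner lies in $\rho^D\Z$.
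\end{proof}

\section{The Lie algebra and the constraint}\label{def}

We fix the integers
\begin{equation}\label{num}
\begin{gathered}
s=10^5,\qquad n=100s-1,\qquad \ell=106s,\qquad m=2\ell,\\
k=10000,\qquad k'=10600,\qquad M=4k,\qquad D=2Mm .
\end{gathered}
\end{equation}
They satisfy $k\ell=k'(n+1)$. The integer $a$ will be chosen last. For a small parameter $t>0$ we put
\begin{equation}\label{par}
h=t^{2\ell-2n}=t^{12s+2},\qquad \ve=h^{1/12},\qquad \delta=\ve^{k-2}\le t^{40m}.
\end{equation}
The vector fields will not depend on $t$. We describe them through the equations of their control system.

\head{1. Common variables.}
Let $H=(\Z/2)^3$, written multiplicatively, act diagonally on $\R^7$ through its seven nontrivial characters. It has no nonzero invariants in $\R^7$ or in $\bigwedge^2\R^7$.

Let $\Pi$ be the plane spanned by $(1,\dots,1)$ and $(1,2,\dots,7)$. We identify it with $\C$ by means of an orthonormal basis $e_1,e_2$. A nonzero vector of $\Pi$ has at most one zero coordinate, while $v\pm\alpha v$ have at least three when $1\ne\alpha\in H$. Hence $\Pi\cap\alpha\Pi=0$. We can therefore choose real-linear maps $\pi_{\sigma\beta}:\R^7\to\C$, for $\sigma,\beta\in H$, such that
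$$\pi_{\sigma\beta}(\sigma e_1)=1,\qquad\pi_{\sigma\beta}(\sigma e_2)=i,\qquad
\pi_{\sigma\beta}(\beta\Pi)=0\ \text{ if }\sigma\ne\beta,\qquad \pi_{\alpha\sigma,\alpha\beta}=\pi_{\sigma\beta}\circ\alpha^{-1}.$$
Put
$$b^\alpha_{\sigma\beta}=\re\pi_{\sigma\beta}(\alpha e_1),\qquad
\tilde b^\alpha_{\sigma\beta}=\im\big(\overline{\pi_{\sigma\beta}(\alpha e_1)}\,\pi_{\sigma\beta}(\alpha e_2)\big).$$
Both numbers equal $1$ if $\alpha=\sigma$, and both vanish if $\alpha=\beta\ne\sigma$.

Take a selector $p^\alpha$, with form $\xd z_\alpha$, for each $\alpha\in H$, and controls $\dot x,\dot y\in\R^7$. The common coordinates are those of the selectors together with $z\in\R$, $X,y\in\R^7$ and $A\in\bigwedge^2\R^7$. They obey
\begin{equation}\label{common}
\xd z=\sum_\alpha\xd z_\alpha,\qquad
\xd X=\xd x-\sum_\alpha\alpha e_1\,\xd z_\alpha,\qquad
\xd A=\tfrac12y\wedge\xd y-\sum_\alpha(\alpha e_1\wedge\alpha e_2)\,\xd z_\alpha .
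\end{equation}
Here $x(\tau)=\int_0^\tau\dot x$ is not a coordinate. We write $\xd x_{\sigma\beta}=\re\pi_{\sigma\beta}(\xd x)$ and $\xd y_{\sigma\beta}=\pi_{\sigma\beta}(\xd y)$.

\head{2. Cells.}
For each $\beta\in H$ we add a {\it cell}, with its own copy of the following variables.

The {\it free variables} are $\omega,\nu,\tilde\nu\in\R$ and $\eta^1,\eta^2\in\C^m$. The derivatives of their real coordinates are controls. We put $\xi^l_j=(\eta^l_j)^{k'}$.

The {\it registers} $\rho,R\in\R$ and $I\in\C$ obey
\begin{equation}\label{reg}
\xd\rho=\omega^{k-1}\xd\nu,\qquad \xd R=\omega^{Dk-2}\xd\tilde\nu,\qquad \xd I=R\,\xd y_{\beta\beta}.
\end{equation}
There are two counters (\ref{cnt}), driven by $(\xi^1,\rho)$ and $(\xi^2,\rho)$. We omit their corner entries from the coordinates, and write $\xd T^l=T^l_{0,m-1}\vt(\xi^l_m,\rho)$.

There are eight real {\it outputs}. Four of them obey
\begin{equation}\label{ws}
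\begin{aligned}
\xd w_0&=R\,\xd z,& \xd w_1&=R\,\xd z-\xd T^1,\\
\xd w_2&=R\,\xd T^1-\rho^D\xd T^2,\qquad& \xd w_3&=(R^k-\rho^{Dk-1})\,\xd T^1 .
\end{aligned}
\end{equation}
With $\theta=\frac12\im(\bar I\,\xd y_{\beta\beta})$, the other four obey
\begin{equation}\label{mus}
\xd\mu_i=f_i\,\xd x_{\beta\beta}+\tilde f_i\,\theta+\sum_\alpha\Big((1-b^\alpha_{\beta\beta})f_i+(1-\tilde b^\alpha_{\beta\beta})R\tilde f_i\Big)\xd z_\alpha ,
\end{equation}
where the pairs $(f_i,\tilde f_i)$, $i=1,\dots,4$, are
$$(\omega^2,0),\qquad(R^2,-R),\qquad(0,\omega^2),\qquad\big(P(\xi^1,\rho)+P(\xi^2,\rho),\,0\big).$$

Finally, let $c$ be $\omega$ or a real coordinate of $\eta=(\eta^1,\eta^2)$. For each such $c$ and each $\sigma\ne\beta$ there is a {\it test} with indices $(\sigma,\beta)$. It consists of $J\in\C$ and $Q\in\R$ with
\begin{equation}\label{tests}
\xd J=c\,\xd y_{\sigma\beta},\qquad
\xd Q=c^2\xd x_{\sigma\beta}-\tfrac12\im(\bar J\,\xd J)+c^2\sum_\alpha\big(\tilde b^\alpha_{\sigma\beta}-b^\alpha_{\sigma\beta}\big)\xd z_\alpha .
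\end{equation}

\head{Remark.}
The purpose of these equations is the following. Suppose that $R=\lambda^{Dk-1}$ and $\rho=\lambda^k$ are constant and nonzero, that $\int\xd z=t$, and that $\int\xd T^l=N_l\rho^D$. Then $w_1=w_2=0$ means that $t=N_1\lambda$ and $N_1=N_2\lambda$, so $t$ and $\lambda$ are rational. Smallness of the $\mu_i$ and of $w_3$ will enforce this regime. When selector $\alpha$ is in use, the tests keep the cells $\beta\ne\alpha$ nearly at rest. At a symmetric end-point, the outputs of cell $\alpha$ equal those of the other cells.

\head{3. Units and corrections.}
We attach to each variable a power of $t$, called its {\it unit}:
\begin{gather*}
[x]=[z]=t,\quad[y]=t^{1/2},\quad[\omega]=[\nu]=[\tilde\nu]=t^\ell,\quad[\eta]=t^{n+1},\quad[\xi]=[\rho]=t^{k\ell},\\
[R]=t^{(Dk-1)\ell},\quad[I]=t^{1/2}[R],\quad[T_{ij}]=[\rho]^{2M(j-i)},\\
[\mu_1]=t[\omega]^2,\quad[\mu_2]=t[R]^2,\quad[\mu_3]=t[\omega]^2[R],\quad[\mu_4]=t[\rho]^4,\\
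[w_0]=t[R],\quad[w_1]=[\rho]^D,\quad[w_2]=[\rho]^{2D},\quad[w_3]=[R]^k[\rho]^D .
\end{gather*}
Working {\it in units} means dividing each variable by its unit. This leaves (\ref{cnt}) and (\ref{reg})--(\ref{mus}) unchanged, except that
\begin{equation}\label{wu}
\xd w_1=t^{1-\ell}R\,\xd z-\xd T^1,\qquad \xd w_2=t^{-\ell}R\,\xd T^1-\rho^D\xd T^2 .
\end{equation}
The equations of a cell are triangular. So the increments of its outputs are polynomials in its initial values, of degree at most some $d_0$ which does not depend on the controls.

We now list some pairs $(o,\phi)$, where $o$ is an output and $\phi$ a monomial of degree at most $d_0$ in the real coordinates of the cell. Each pair is given a {\it tolerance}, which is a power of $t$.
$$
\begin{array}{l|l|l}
o&\phi&\text{tolerance}\\ \hline
\mu_1,\mu_2&1&h\\
\mu_3&1&h^{3/2}\\
\mu_1,\dots,\mu_4&\text{nonconstant, in }\omega,\eta,\rho,R,I&t^{-1}\\
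w_0&1&1\\
w_1,w_2,w_3&\text{in }\eta,\rho,R,\text{ divisible by }\rho\text{ or }R\text{ or of degree}\ge M\text{ in }\eta&t^{-m}
\end{array}
$$
Let $[\phi]$ be the product of the units of the factors of $\phi$, where $\re I$ and $\im I$ are counted with the unit $[R]$. Define $\chi=\chi(o,\phi)\in\frac12\Z$ by
\begin{equation}\label{chi}
t^\chi=\min\big\{t^{n+1/2},\ \text{tolerance}\cdot[o]/[\phi]\big\},\qquad 0<t<1 .
\end{equation}
Nothing in this list depends on $a$. Let $a$ be any even integer so large that
\begin{equation}\label{a}
t^a\le t^{50m}[o]\quad\text{for all outputs }o\text{ and }0<t<1 .
\end{equation}
For each listed pair and all $\alpha\ne\beta$ in $H$ we introduce one more control, called a {\it correction}. Its vector field is
\begin{equation}\label{corr}
(p^\alpha_{01})^{d}\,\phi\,\frac{\partial}{\partial o},\qquad d=a(\chi-n)\ge a/2,
\end{equation}
where $\phi$ and $o$ belong to cell $\beta$.

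The resulting family of polynomial vector fields, one for each control, is triangular. Its origin corresponds to the identity matrices in the selectors and counters. The fields are linearly independent over $\R$: the corrections are distinct monomial fields vanishing at the origin, and the other fields are independent at the origin.

A copy of $K_0$ acts on each selector. The group $H$ acts on $X,y,A$, fixes $z$, and permutes the selectors, the cells and the tests by translating all their indices. Together they form a finite $2$-group $K=K_0^H\rtimes H$, which permutes the vector fields up to sign.

\begin{Definition}{\rm
From now on, $S\subset\mathfrak g$ and $G$ are the constraint and the nilpotent Lie group which Section 2 associates with this family. For $g\in G$ we denote by $z(g)$ and $w_0(g)$ the coordinates of $0\cdot g$, the latter taken in cell $1$. Where $z>0$, we define a continuous function $\lambda$ by $w_0=z\lambda^{Dk-1}$; note that $Dk-1$ is odd.}
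\end{Definition}

\section{Symmetric end-points}

We study the points of $G^K$ with $z=t$ whose minimal action exceeds
$$E(t)=c_0t^{2/a}+4\pi t+t^2$$
by at most $O(t^{2n})$. We always assume that
\begin{equation}\label{range}
\hat\lambda=\lambda/t^{\ell}\in[\tfrac12,2].
\end{equation}

\head{1. Symmetric end-points -- existence.}

\begin{theo}\label{ex}
There is a constant $C_0$ with the following property. Let $N_1,N_2$ be positive integers such that $t=N_1^2/N_2$ is small enough and $\lambda=N_1/N_2$ satisfies {\rm(\ref{range})}. Then there is $g\in G^K$ with
$$z(g)=t,\qquad\lambda(g)=\lambda,\qquad W(g)\le E(t)+C_0t^{2n}.$$
\end{theo}

\begin{proof}
Note that $N_1=t/\lambda\ls t^{1-\ell}$ and $N_2=t/\lambda^2\ls t^{1-m}$.

{\it The control.} Selector $1$ runs the loop $t^{1/a}u^*$, and the other selectors rest. We take $\dot x=te_1$, and $\dot y=t^{1/2}\dot Y$ for a standard circle $Y$ in $\Pi$. These controls have total action $E(t)$. The free variables of the cells $\beta\ne1$ rest. Those of cell $1$ move as follows, in units.

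On $[0,h]$ the displacement of $\omega$ is $\sin(\pi\tau/h)$. There we put $\dot\nu=\hat\lambda^kv$ and $\dot{\tilde\nu}=\hat\lambda^{Dk-1}\tilde v$, where $v,\tilde v$ are given by Lemma \ref{load} for $d=k-1$ and $d=Dk-2$. On $[1-h,1]$ we use the second half of that lemma in the same way, with the opposite signs for $\dot\nu$ and $\dot{\tilde\nu}$. In between, these three variables rest.

Consider the rectifiable loop $\big(\hat\lambda^k(1+e^{i\varphi})\big)^{1/k'}$, $|\varphi|\le\pi$, based at $0\in\C$. Interpret the $j$th letter as this displacement of $\eta^l_j$. During $[\frac14,\frac34]$ let $\eta^l$ run, at constant speed, through the word of Lemma \ref{count}(a) for $N_l$. Its length is $O(t^{-1})$.

In the original variables these motions have action $O(t^{2\ell}/h+t^{2n+2}t^{-2})=O(t^{2n})$.

{\it The flow without corrections.} In view of (F2), we follow the control from an arbitrary initial point, whose coordinates carry the superscript $0$. All common coordinates return to their initial values, except $z$, which increases by $t$. The tests of cell $1$ do not move, since $\pi_{\sigma1}(\Pi)=0$ for $\sigma\neq1$. In a test of another cell $c$ is constant. So $J$ returns, and the increments of the three terms of $Q$ in (\ref{tests}) cancel.

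In a cell $\beta\ne1$ the register $I$ returns, while $\rho$, $R$ and the counters rest. By (\ref{ws}) and (\ref{mus}), the outputs $\mu_i$ increase by $t(f_i+R\tilde f_i)$, the outputs $w_0,w_1$ increase by $tR$, and $w_2,w_3$ do not change. Cell $1$ would receive the same increments if its free variables rested. We call them the {\it rest increments}.

Now consider cell $1$, in units. The free variables return. By Lemma \ref{load}, whatever $\omega^0$ is,
$$\rho=\rho^0+\hat\lambda^k,\qquad R=R^0+\hat\lambda^{Dk-1}\qquad\text{on }[h,1-h],$$
both registers return, and $\int f\,\xd R=\hat\lambda^{Dk-1}(f(0)-f(1))$ for $f\in\mathcal V$. Integration by parts shows that $I$ returns and that
$$\int R\,\xd z=R^0+\hat\lambda^{Dk-1},$$
for every initial point of the selector.

Let $c^l_j$ be the integral of $\vt(\xi^l_j,\rho)$ over one letter. It is a polynomial in $\eta^0,\rho^0$ with bounded coefficients. By Lemma \ref{count}(a), the counters return and $\int\xd T^l=N_l\prod_jc^l_j$. If $\rho^0=0$ and $\eta^0$ is small, then during one letter $\xi^l_j$ winds once around $\rho$ and stays within $O(|\eta^0|)$ of the circle $|\zeta-\rho|=\rho$. By (\ref{form}),
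\begin{equation}\label{cl}
c^l_j=\hat\lambda^{2Mk}+(\text{terms divisible by }\rho^0\text{ or of degree}\ge M\text{ in }\eta^0).
\end{equation}
The coefficient of $\xd z_1$ in (\ref{mus}) vanishes in cell $1$. We conclude that each output $o$ of cell $1$ changes by its rest increment plus a polynomial $\Psi_o$ in $\omega^0,\eta^0,\rho^0,R^0,I^0$. This polynomial depends on no other initial values, and it is affine in $I^0$.

{\it The size of $\Psi_o$.} We claim that $\Psi_o$ contains only monomials $\phi$ for which $(o,\phi)$ is listed, and that their coefficients in the original variables are $O(t^{\chi(o,\phi)})$. We check the two bounds in (\ref{chi}). We use the fact that the coefficients of a polynomial of bounded degree are controlled by its supremum on the unit ball.

In the original variables, the free variables have variation $O(t^n)$, while $x$ and $y$ have variation $O(t^{1/2})$. For bounded initial values this gives $\Psi_{\mu_i}=O(t^{n+1/2})$ and $\int|\xd T^l|=O(t^{nm})$. Also $\Psi_{w_0}=t\lambda^{Dk-1}$. This proves the first bound.

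For the second bound we work in units. For bounded initial values, $\omega,\eta,\rho,R,I$ stay bounded. So the coefficients of $\Psi_{\mu_i}$ are $O(1)$, and the convention on $I$ in $[\phi]$ costs at most a factor $t^{-1/2}$. The constant terms are found by starting from the origin. Then $\omega$ and $R-\hat\lambda^{Dk-1}$ are supported in the two intervals of length $h$, on which $I=O(h)$, and $f_4$ vanishes identically. Hence the constant terms for $\mu_1,\dots,\mu_4$ are $O(h)$, $O(h)$, $O(h^2)$ and $0$.

Next, $\Psi_{w_0}=\hat\lambda^{Dk-1}$. With the values of $\rho$ and $R$ on $[h,1-h]$, we have
\begin{gather*}
\Psi_{w_1}=t^{1-\ell}\hat\lambda^{Dk-1}-N_1\prod_jc^1_j,\qquad
\Psi_{w_2}=t^{-\ell}RN_1\prod_jc^1_j-\rho^DN_2\prod_jc^2_j,\\
\Psi_{w_3}=(R^k-\rho^{Dk-1})N_1\prod_jc^1_j .
\end{gather*}
Their coefficients are $O(t^{-m})$. Their constant terms vanish, because $t=N_1\lambda$ and $N_1=N_2\lambda$. By (\ref{cl}), all their other monomials are listed. The claim follows.

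{\it The corrections.} We return to the original variables. Let $\beta\ne1$, and let $\gamma\phi$ be a term of $\Psi_o$. Give the field (\ref{corr}) with $\alpha=1$ the control $\gamma t^{-d/a}v_d$. This control is $O(t^{\chi-d/a})=O(t^n)$.

If $\phi$ does not contain $I$, it is constant in time in cell $\beta$. By (\ref{gate}), $o$ then gains exactly $\gamma\phi$, whatever the initial value of $p^1_{01}$ is. If $\phi=\phi'\re I$, its initial value equals
$$\phi'\re I(\tau)-\phi'R\,\re\int_0^\tau\xd y_{\beta\beta}$$
at every time $\tau$. The pair $(o,\phi'R)$ has the same $d$ as $(o,\phi)$. We add to its control the previous one multiplied by $-\re\int_0^\tau\xd y_{\beta\beta}$, and $o$ gains the initial value of $\gamma\phi$. The case of $\im I$ is the same. Corrections change only outputs, on which no equation depends.

The total action is now $E(t)+O(t^{2n})$. The flow adds $t$ to $z$, adds to the outputs of every cell the same polynomials in the coordinates of that cell, and fixes all other coordinates. It commutes with $K$, so its end-point $g$ lies in $G^K$ by (F2). Finally, $w_0(g)=t\lambda^{Dk-1}$.
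\end{proof}

\head{2. Symmetric end-points -- rigidity.}
We now show that, up to very small errors, no other values of $(z,\lambda)$ occur.

\begin{theo}\label{rig}
Fix $C_1>0$. Let $g\in G^K$ be such that $t=z(g)>0$ is small enough, $\lambda=\lambda(g)$ satisfies {\rm(\ref{range})}, and $W(g)\le E(t)+C_1t^{2n}$. Then there are positive integers $N_1,N_2\ls t^{-m}$ with
$$|t-N_1^2/N_2|+|\lambda-N_1/N_2|\le t^{30m}.$$
\end{theo}

\begin{proof}
Take a minimizing control for $g$, and follow it from the origin of $\mathcal X$. By (F1), all selectors run loops, $X$, $y$ and $A$ vanish at time $1$, and the final values in the cells are invariant under $H$. Applying an element of $H$ to the control does not change $g$. So we may assume that selector $1$ has the largest action. Let $E'$ be the total action of the other selectors.

\medskip
{\it Step 1: the common variables.} By (\ref{sel}), $\sum_{\alpha\ne1}\int|\xd z_\alpha|\le E'^{\,a/2}$. Write $y=y_\Pi+y_\perp$ for the orthogonal decomposition. By (\ref{common}),
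$$x(1)=te_1+O(E'^{\,a/2}),\qquad\area y_\Pi=t+O(E'^{\,a/2}).$$
Let $E''$ be the action of all free variables and corrections. Then (\ref{conc}) and (\ref{iso}) give
$$\tfrac12E'+\|\dot x-te_1\|^2+\|\dot y_\perp\|^2+\tfrac12\dist\big(\dot y_\Pi,\C e^{2\pi i\tau}\big)^2+E''\le C_1t^{2n}+O(E'^{\,a/2}).$$
Since $E'\le W(g)$ is small, the last term is absorbed on the left. So every term on the left is $O(t^{2n})$. Using the value of $\area y_\Pi$ once more, we find a standard circle $Y$ in $\Pi$ such that, in units,
\begin{equation}\label{car}
\|\dot x-e_1\|+\|\dot y-\dot Y\|\ls t^{n-1},\qquad\|\dot z_1\|\ls1 .
\end{equation}

In the original variables all coordinates stay bounded, by triangularity. For $\alpha\ne1$ we have $\int|\xd z_\alpha|\ls t^{na}$ and $p^\alpha_{01}=O(t^n)$. So the terms with $\xd z_\alpha$, and the corrections containing $p^\alpha_{01}$, contribute $O(t^{na/2})$ to any coordinate. By (\ref{a}), this is $O(t^{50m})$ in the unit of any output, and also in the unit $t^{2n+1}$ used for $Q$ below. It is smaller than all errors which follow, and we drop these contributions. In particular, no correction remains in cell $1$.

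\medskip
{\it Step 2: the cells $\beta\ne1$.} Let $c$ be a tested variable of cell $\beta$. For the moment measure $c,J,Q$ in the units $t^n,t^{n+1/2},t^{2n+1}$, so that $\|\dot c\|\ls1$. By $H$-invariance, the test $(1,\beta)$ has the same final values as the corresponding test $(\beta,1)$. In both of them the coefficient of $\xd z_1$ in (\ref{tests}) is zero. Since $\pi_{\beta1}(\Pi)=0$, it follows from (\ref{car}) that these final values are $O(t^{n-1})$.

Lemma \ref{test}, applied to the test $(1,\beta)$, gives $\|c-\langle c\rangle\|^2\ls t^{n-1}$. We have $\sup|c-\langle c\rangle|^2\le2\|c-\langle c\rangle\|\|\dot c\|$ and $c(0)=0$. Hence $c=O(t^{(n-1)/4})$.

From now on we use the units of Section \ref{def}. In every cell,
\begin{equation}\label{en}
\|\dot\omega\|+\|\dot\nu\|+\|\dot{\tilde\nu}\|\ls h^{-1/2},\qquad\|\dot\eta\|\ls t^{-1}.
\end{equation}
Since $(n-1)/4+n-\ell=19s-\frac32\ge18s+4$, in cell $\beta$ we obtain successively
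$$|\omega|+|\eta|\ls t\,h^{3/2},\qquad|\rho|+|R|+|I|\ls h^{3(k-1)/2}h^{-1/2}\le\delta,\qquad\int|\xd T^l|\ls t^{-m}\delta .$$
In the original variables, a correction containing $p^1_{01}$ contributes $O(t^{d/a}t^n\sup|\phi|)=O(t^\chi\sup|\phi|)$. In units, this is at most a constant times the tolerance times $\sup|\phi|$. Now $\phi=O(th^{3/2})$ in the third row of the table, and $\phi=O(\delta)$ in the last row. Together with (\ref{ws})--(\ref{wu}), this bounds the final values in cell $\beta$:
\begin{equation}\label{fin}
\mu_1,\mu_2=O(h),\qquad\mu_3,\mu_4,\eta,I=O(h^{3/2}),\qquad w_1,w_2,w_3=O(t^{-2m}\delta).
\end{equation}
By $H$-invariance, (\ref{fin}) also holds for the final values in cell $1$. The rest of the proof takes place in that cell. We write $x,y$ for $x_{11},y_{11}$, so that $\xd\mu_i=f_i\,\xd x+\tilde f_i\theta$.

\medskip
{\it Step 3: the registers are almost constant.} By (\ref{en}), $\omega^2\ls h^{-1}$. So (\ref{car}) and the bound for $\mu_1$ give $\|\omega\|^2\ls h+t^{n-1}h^{-1}\ls h$. It follows that $\sup\omega^2\le2\|\omega\|\|\dot\omega\|\ls1$ and
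\begin{equation}\label{var}
\int|\omega|\,\big(|\xd\nu|+|\xd\tilde\nu|\big)\ls1 .
\end{equation}
Hence $\rho$ and $R$ are bounded.

Since $\mu_2(1)=\int R^2\xd x-\area I$, Lemma \ref{test} yields $\|R-\langle R\rangle\|\ls h^{1/2}$. Therefore
$$\hat\lambda^{Dk-1}=\int R\,\xd z=\langle R\rangle+O(h^{1/2}),\qquad I(\tau)=\langle R\rangle Y(\tau)+O(h^{1/2}).$$
In particular, $\langle R\rangle$ is bounded below by a positive constant. Inserting the second relation into $\mu_3(1)=\int\omega^2\theta$, we get
$$\int_0^1\omega^2(1-\cos2\pi\tau)\,\xd\tau\ls h^{3/2}.$$

Call $[\ve,1-\ve]$ the {\it middle}, and its complement the {\it ends}. The integral of $\omega^2$ over the middle is $O(h^{3/2}\ve^{-2})=O(h^{4/3})$. So on the middle $\omega^2\ls h^{4/3}+h^{2/3}h^{-1/2}\ls\ve^2$. By (\ref{reg}) and (\ref{var}), there are bounded constants $\rho_*,R_*$ with
\begin{equation}\label{frozen}
\rho=\rho_*+O(\delta),\qquad R=R_*+O(\delta)\qquad\text{on the middle}.
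\end{equation}

\medskip
{\it Step 4: the paths $\xi^l$ follow the circles.} Put $f=f_4\ge0$ and $F=\sup f$. By (\ref{en}), $\eta=O(t^{-1})$. Hence $F\ls t^{-4k'}$ and $\|\dot f\|\ls t^{-4k'}h^{-1/2}$. From (\ref{car}) and the bound for $\mu_4$ we get
$$\langle f\rangle\ls h^{3/2}+t^{n-1-4k'}\ls h^{3/2}.$$
As $f(0)=0$, we have $F^2\le2\|f\|\|\dot f\|$. Also $\|f\|^2\le F\langle f\rangle$. Since $3s>8k'$, these inequalities give
$$F^3\le4\langle f\rangle\|\dot f\|^2\ls h^{1/2}t^{-8k'}\le h^{1/4}=\ve^3 .$$
Thus $P(\xi^l,\rho)\ls\ve$ at all times. In particular, $\xi^l$ and $\eta$ are bounded, and $\xi^l$ has length $O(t^{-1})$.

On the ends, (\ref{en}) and (\ref{fin}) give $|\eta|\ls\ve^{1/2}t^{-1}+h^{3/2}$, whence $|\xi^l|\le\ve$. So the forms $\vt(\xi^l_j,\rho)$ and $\vt(\xi^l_j,\rho_*)$ are $O(\ve^M)$ there. Consequently
\begin{equation}\label{tv}
\int|\xd T^l|\ls t^{-m},\qquad\int_{\rm ends}|\xd T^l|\ls t^{-m}\delta .
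\end{equation}
Together with (\ref{frozen}), this also shows that $P(\xi^l,\rho_*)\ls\ve$ on all of $[0,1]$, and that replacing $\rho$ by $\rho_*$ in (\ref{cnt}) changes $T_l:=\int\xd T^l$ by $O(t^{-m}\delta)$.

\medskip
{\it Step 5: arithmetic.} By (\ref{sel}), the variation of $z$ on the ends is $O(\ve^{a/2})=O(\delta)$. So (\ref{frozen}) gives
$$R_*=\int R\,\xd z+O(\delta)=\hat\lambda^{Dk-1}+O(\delta).$$
By (\ref{frozen}) and (\ref{tv}), the bounds for $w_1,w_2,w_3$ say that the three numbers
\begin{equation}\label{three}
t^{1-\ell}R_*-T_1,\qquad t^{-\ell}R_*T_1-\rho_*^DT_2,\qquad(R_*^k-\rho_*^{Dk-1})T_1
\end{equation}
are $O(t^{-2m}\delta)$. The first of these bounds shows that $T_1\ge1$. The third then gives $\rho_*=\hat\lambda^k+O(t^{-2m}\delta)$, since $Dk-1$ is odd.

We can now apply Lemma \ref{count}(b), with the constant $\rho_*$, with $\epsilon$ a fixed multiple of $\ve^{1/4}$, and with $\Lambda=O(t^{-1})$. It provides integers $N_l=O(t^{-m})$ such that
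$$T_l=N_l\rho_*^D+O(t^{-m}\delta)=N_l\hat\lambda^{Dk}+O(t^{-3m}\delta).$$
Substitute this into the first two expressions in (\ref{three}), and recall that $\lambda=t^\ell\hat\lambda$ and $\delta\le t^{40m}$. We obtain
$$N_1\lambda=t+O(t^{36m}),\qquad N_2\lambda=N_1+O(t^{36m}).$$
So $N_1$ and $N_2$ are positive, $\lambda=N_1/N_2+O(t^{36m})$, and $t=N_1^2/N_2+O(t^{35m})$.
\end{proof}

\section{Topology of small balls}

Theorem \ref{ex} supplies many symmetric points near the boundary of a small ball, and Theorem \ref{rig} separates them from one another. This gives our main result.

\begin{theo}\label{main}
For every $N>0$ there are a finite-dimensional nilpotent Lie algebra $\mathfrak g$, a generating Euclidean subspace $S\subset\mathfrak g$, and $r_0>0$ with the following property. In the simply connected group $G$, with the left-invariant sub-Riemannian metric defined by $S$, every open ball, closed ball and sphere of radius $0<r<r_0$ has total mod $2$ Betti number at least $r^{-N}$.

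In particular, no sufficiently small ball of $G$ is contractible or homeomorphic to a Euclidean ball, and no sufficiently small sphere is homotopy equivalent to a Euclidean sphere.
\end{theo}

\begin{proof}
Take the group of Section \ref{def} with $a\ge N$. By left invariance it suffices to consider the identity as the center. For small $r$ define $t_*>0$ by
$$E(t_*)+(C_0+1)t_*^{2n}=r^2 .$$
Then $t_*\le r^a$, because $c_0\ge1$. Let $\Delta=[t_*-t_*^{2n+2},t_*]$. The derivative of $E$ is $O(1/t)$, so
\begin{equation}\label{win}
E(t)+C_0t^{2n}<r^2\le E(t)+(C_0+2)t^{2n}\qquad\text{for }t\in\Delta .
\end{equation}

Put $N_1=\lceil t_*^{1-\ell}\rceil$. As $t$ runs over the middle third of $\Delta$, the number $N_1^2/t$ runs over an interval of length at least $\frac13N_1^2t_*^{2n}\ge\frac13t_*^{-12s}$. For small $r$ this interval contains at least $r^{-N}$ integers $N_2$. For each of them, Theorem \ref{ex} and (\ref{win}) give a point of $B_r^K$ at which $(z,\lambda)=(N_1^2/N_2,N_1/N_2)$.

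Around each of these pairs draw the closed square of half-side $t_*^{3m}$ in the $(z,\lambda)$-plane. On these squares $t=z$ belongs to $\Delta$, and (\ref{range}) holds. Two distinct fractions with denominators $O(t_*^{-m})$ differ by at least a constant times $t_*^{2m}$. Hence the squares are disjoint, and their boundaries are at distance at least $t_*^{3m}$ from all pairs of such fractions. By Theorem \ref{rig} with $C_1=C_0+2$, no point of $\bar B_r^K$ is mapped by $(z,\lambda)$ to the boundary of a square.

The preimages of the squares are therefore disjoint subsets of $\bar B_r^K$ which are open and closed in it. Each of them meets $B_r$. Each also meets $\Sigma_r$. Otherwise it would be a nonempty open and closed subset of the connected group $G^K$ which does not contain the identity. Thus each of $B_r^K$, $\bar B_r^K$ and $\Sigma_r^K$ contains at least $r^{-N}$ disjoint nonempty open and closed subsets. The Smith inequality (\ref{smith}) completes the proof.
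\end{proof}

\head{Remark.}
The rescaled balls of $G$ converge, in the Gromov--Hausdorff sense, to the unit ball of a Carnot group, which is a topological ball. So the tangent cone does not determine the topology of small balls even for homogeneous spaces, and the index condition of \cite{RR} cannot simply be dropped for Lie groups.

The proof also shows that the number of connected components of $B_r\cap G^K$ is unbounded as $r\to0$. In exponential coordinates $G^K$ is a linear subspace. Consequently, the germ of the minimal action at the identity is not definable in any o-minimal expansion of the real field, although the constraint is linear, the Lagrangian is quadratic, and the group law is polynomial.

\end{document}
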